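\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\h}{\mathsf{h}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Id}{\operatorname{Id}}

\begin{document}

\title{Return times and $p$-adic Littlewood-type problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Einsiedler and Kleinbock proved that the exceptions to the $p$-adic
Littlewood conjecture, and to its version with a $p$-adic parameter, form
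a countable union of sets of box dimension zero. Their argument rests on
Lindenstrauss's measure classification theorem. We give a short proof that
classifies no measures. From ergodic theory it needs only Birkhoff's
theorem, Kac's lemma and the basic rules for conditional entropy.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The conjecture and the theorems}
A real number $u$ is badly approximable if $q\langle qu\rangle$ stays away
from zero for positive integers $q$, where $\langle\cdot\rangle$ is the
distance to $\ZZ$. Such numbers form a set of Hausdorff dimension one.
According to a conjecture of de~Mathan and Teuli\'e \cite{MT}, none of
them survives the insertion of a $p$-adic factor: for each prime $p$ and
each $u\in\RR$ one should have
\begin{equation}\label{e:MT}
 \liminf_{q\to\infty}\,q\cdot|q|_p\cdot\langle qu\rangle=0.
\end{equation}
Our purpose is to give a simple proof of the following two results of
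Einsiedler and Kleinbock \cite[Thms.~1.1 and~1.2]{EK}. Box dimension
always means upper box dimension.

\begin{theorem}\label{t:MT}
The real numbers $u$ for which \eqref{e:MT} fails form a countable union
of sets of box dimension zero, and hence a set of Hausdorff dimension zero.
\end{theorem}

\begin{theorem}\label{t:main}
Let $v\in\QQ_p$. The real numbers $u$ for which the condition
\begin{equation}\label{e:EK}
 \liminf_{|q|,|q_0|\to\infty}|q|\cdot|qu-q_0|\cdot|qv-q_0|_p=0
 \qquad(q,q_0\in\ZZ)
\end{equation}
fails form a countable union of sets of box dimension zero, and hence a
set of Hausdorff dimension zero.
\end{theorem}

\subsection{Connection to measure rigidity}
The proof in \cite{EK} is modelled on the work of Einsiedler, Katok and
Lindenstrauss \cite{EKL} on Littlewood's conjecture. It has three parts.
\begin{enumerate}
\item[(i)] An exceptional $u$ gives a bounded orbit of a cone in a
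diagonal group of rank two.
\item[(ii)] A compactly supported measure invariant under that group has
zero entropy for the real diagonal flow.
\item[(iii)] If the orbits in (i) formed a set of positive dimension, they
would produce a measure contradicting (ii).
\end{enumerate}
The difficulty lies in (ii), which is deduced there from Lindenstrauss's
theorem \cite[Thm.~1.1]{L}. That theorem is proved by the low entropy
method, which involves leafwise measures, a maximal inequality for actions
that do not preserve the measure, and a delicate form of Ratner's shearing
argument \cite{Ra}. Einsiedler and Lindenstrauss \cite{EL} later found a
second route to the classification, through quantitative recurrence for
leafwise measures, their product structure, and Ratner's measure
classification. We know of no earlier proof of Theorem~\ref{t:MT} or
\ref{t:main} that avoids such a classification.

We keep parts (i) and (iii), and reprove them in a form that needs no
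$p$-adic groups. What is new is a direct proof of (ii).

\subsection{Outline of the proof}
We work with descending chains $y$ of lattices in $\RR^2$. A diagonal
matrix $a$ acts on chains, and so does the shift $S$, which commutes with
all of $\SL(2,\RR)$. Let $Z(y)$ be the set of limit points of the members
of $y$, rescaled to covolume one. Part (ii) comes from three observations
about a compactly supported invariant measure.

First, two nearby chains with the same past under $a$ and the same set $Z$
differ by a diagonal matrix, since otherwise $Z$ would contain an almost
unipotent orbit. So $a$ has zero entropy relative to $Z$. Second, $Z$ is
$S$-invariant, so by Kac's lemma there is an $n=e^{o(N)}$ such that the
first lattices of $y$ and $S^ny$ stay close for $N$ steps of $a^{-1}$.
Third, at the moment when these two lattices separate, the horizontal axis
is exponentially close to an eigendirection of the matrix relating them.
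There are only subexponentially many candidates for that matrix, and so
the entropy of $a$ is zero.

The closest precedent is \cite{EL}. There too, zero entropy relative to a
suitable factor is shown to force impossibly fast recurrence. In
\cite{EL} the factor is given by leafwise measures, the recurrence is
along unipotent directions, and the contradiction is Diophantine. Here the
recurrence is under the measure preserving map $S$, and we finish by
counting. Our first observation is a topological variant of the way Katok
and Spatzier \cite{KS} use the ergodic components of a singular element.
Comparing a point with its returns under a commuting map is the starting
point of \cite{L}, and the polynomial \eqref{e:quadratic} is the one
behind shearing in \cite{Ra,L}. Bounding return times by entropy through
Kac's lemma goes back to Wyner and Ziv \cite{WZ}; see also \cite{OW}.

Parts (i), (ii) and (iii) occupy \S\ref{s:dyn}, \S\ref{s:zero} and
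\S\ref{s:box}. They are combined in \S\ref{s:concl}, where we also obtain
the $\cD$-adic version of Theorem~\ref{t:MT} for all sequences $\cD$ with
bounded ratios.

\section{Dynamical reformulation of conditions \eqref{e:MT} and
\eqref{e:EK}}\label{s:dyn}

\subsection{Chains of lattices and Mahler's criterion}
Until \S\ref{s:concl}, $p\ge2$ may be any integer. Vectors and matrices
carry the maximum norm. Let $G=\SL(2,\RR)$, and for $t,s\in\RR$ put
\[
 a^t=\begin{pmatrix}p^{-t/2}&0\\0&p^{t/2}\end{pmatrix},\qquad
 U_s=\begin{pmatrix}1&0\\s&1\end{pmatrix}.
\]
We write $a=a^1$. For $g=(g_{ij})\in G$ we have
\begin{equation}\label{e:conj}
 a^tga^{-t}=\begin{pmatrix}g_{11}&p^{-t}g_{12}\\p^tg_{21}&g_{22}\end{pmatrix}.
\end{equation}
Let $X$ be the space of lattices of covolume one in $\RR^2$. A
\emph{basis} of $\Lambda\in X$ is a matrix $B\in G$ with
$B\ZZ^2=\Lambda$. For $0<\delta<1$ the set
\[
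 K_\delta=\{\Lambda\in X:\|w\|\ge\delta\text{ for all nonzero }w\in\Lambda\}
\]
is compact, by Mahler's criterion.

A \emph{chain} is a sequence of lattices
$y=(\Lambda_0\supset\Lambda_1\supset\cdots)$ such that $\Lambda_0\in X$
and, for all $n$,
\[
 2\le[\Lambda_n:\Lambda_{n+1}]\le p
 \quad\text{and}\quad \Lambda_0/\Lambda_n\text{ is cyclic}.
\]
Write $r_n=[\Lambda_0:\Lambda_n]\le p^n$ and $\pi(y)=\Lambda_0$. Let
$\Omega$ be the space of chains, with termwise convergence. The set
$\Omega_0=\pi^{-1}(\ZZ^2)$ is closed in a product of finite sets. So it is
compact, and therefore so is $\pi^{-1}(K_\delta)$. The group $G$ acts on
$\Omega$ termwise, and commutes with the continuous map
\[
 Sy=(r_1^{-1/2}\Lambda_1\supset r_1^{-1/2}\Lambda_2\supset\cdots).
\]
Thus $\pi(S^ny)=r_n^{-1/2}\Lambda_n$. Since $\Lambda_0/m\Lambda_0$ is not
cyclic for an integer $m>1$,
\begin{equation}\label{e:distinct}
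 \pi(S^ny)\ne\pi(y)\qquad\text{for all }n\ge1.
\end{equation}

\subsection{Approximation and cone orbits}
Let $E_\delta$ be the set of $u\in[-1/\delta,1/\delta]$ for which some
$y\in\Omega_0$ satisfies
\begin{equation}\label{e:cone}
 \pi(a^tS^nU_uy)\in K_\delta\qquad\text{for all integers }t\ge n\ge0.
\end{equation}
These sets increase as $\delta$ decreases.

\begin{proposition}\label{p:dani}
Let $u$ be an irrational number lying in no $E_\delta$, and let
$y=(\Lambda_n)\in\Omega_0$. Then there is a sequence of triples
$(n,q,q_0)$ with $(q,-q_0)\in\Lambda_n$ along which
\[
 |q|,|q_0|\to\infty,\qquad qu-q_0\to0,\qquad
 r_n^{-1}|q|\cdot|qu-q_0|\to0.
\]
\end{proposition}

\begin{proof}
For every small $\delta$ condition \eqref{e:cone} fails. So there are
$t\ge n\ge0$ and a nonzero $(q,-q_0)\in\Lambda_n$ with
\[
 r_n^{-1/2}p^{-t/2}|q|<\delta,\qquad r_n^{-1/2}p^{t/2}|qu-q_0|<\delta.
\]
The product of these inequalities is $r_n^{-1}|q|\cdot|qu-q_0|<\delta^2$.
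Since $p^t\ge r_n$, the second one gives $|qu-q_0|<\delta$. As $u$ is
irrational, this forces $|q|,|q_0|\to\infty$ when $\delta\to0$.
\end{proof}

Our task is thus to show that $E_\delta$ has box dimension zero. From now
on we fix $\delta$, write $K=K_\delta$, and put
\[
 Y=\{y\in\Omega:\pi(a^tS^ny)\in K\text{ for all }t\in\ZZ,\ n\ge0\}.
\]
This set is compact, $aY=Y$ and $SY\subset Y$. Each coordinate axis is
contracted by $a$ or by $a^{-1}$, so
\begin{equation}\label{e:axes}
 \text{no lattice in $\pi(Y)$ has a nonzero vector on a coordinate axis.}
\end{equation}

\subsection{A partition}
Choose $\beta$ so that every lattice in $K$ has a basis of norm at most
$\beta$. Let $\rho\in(0,1)$ be sufficiently small in terms of $p$ and
$\delta$. Implied constants may depend on $p,\delta,\rho$, except that
those in $O(\rho)$ depend only on $p$ and $\delta$. In particular, two
integer matrices that differ by $O(\rho)$ are equal.

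Divide the space of $2\times2$ matrices into half-open cubes by the grid
$\rho\ZZ^4$, and list the finitely many cubes that meet
$\{\|B\|\le\beta\}$. The \emph{label} of $y\in\Omega$ is the first cube on
the list that contains a basis of $\pi(y)$; an extra label is used if
there is no such cube. If $\pi(y)\in K$ there is one, and we denote the
basis in it by $B(y)$. It is unique, because two such bases $B,B'$ give an
integer matrix $B^{-1}B'=\Id+O(\rho)$.

Let $\cP$ be the finite Borel partition of $\Omega$ by labels. For any
partition $\cQ$ we write $\cQ_i^j=\bigvee_{t=i}^ja^{-t}\cQ$. Thus
$\cP_i^j$ records the labels of $a^iy,\dots,a^jy$.

\begin{lemma}\label{l:shadow}
\textup{(a)} If $\pi(y),\pi(ay)\in K$, then the matrix
$\gamma(y)=B(ay)^{-1}aB(y)\in\SL(2,\ZZ)$ depends only on the labels of $y$
and $ay$.

\textup{(b)} Let $i\le0\le j$. Suppose that $a^ty$ and $a^ty'$ lie in
$\pi^{-1}(K)$ and have the same label for each integer $t\in[i,j]$. Then
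$g=B(y')B(y)^{-1}$ satisfies $a^tga^{-t}=\Id+O(\rho)$ for all these $t$.
\end{lemma}

\begin{proof}
The two labels determine the integer matrix $\gamma(y)$ up to $O(\rho)$,
which proves (a). By (a) and induction in both directions,
$a^tga^{-t}=B(a^ty')B(a^ty)^{-1}$. These two bases lie in the same cube,
which proves (b).
\end{proof}

Conversely, orbits that stay a bounded distance apart have few sequences
of labels.

\begin{lemma}\label{l:count}
Let $y\in Y$ and $T\ge1$, and let $J$ be an interval of length
$O(p^{-T})$. Then the set $Y\cap\{a^\tau U_sy:|\tau|\le1,\ s\in J\}$ meets
$O(T^2)$ elements of $\cP_1^T$.
\end{lemma}

\begin{proof}
Let $b$ range over the matrices $a^\tau U_s$ in question, and fix one of
them, $b_0$, with $b_0y\in Y$. For $1\le t\le T$ let $W_t$ be the set of
$w\in\pi(y)$ such that $\|a^tbw\|\le\beta+1$ for some $b$. By
\eqref{e:conj} the matrices $a^tb_0b^{-1}a^{-t}$ have norm $O(1)$. Hence
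$a^tb_0W_t$ consists of vectors of norm $O(1)$ in a lattice from $K$, and
so $|W_t|=O(1)$.

The label of $a^tby$ is determined by comparing the coordinates of the
vectors $a^tbw$, $w\in W_t$, with $O(1)$ grid values $k\rho$. Put
$\theta=p^{-\tau/2}$. These comparisons are given by the signs of
\[
 p^{-t/2}w_1\theta-k\rho\qquad\text{and}\qquad
 p^{t/2}(w_2+w_1s)-k\rho\theta.
\]
In total we have $O(T)$ affine functions of $(\theta,s)$. They have
$O(T^2)$ sign patterns, since $O(T)$ lines divide the plane into $O(T^2)$
faces, edges and vertices.
\end{proof}

\section{Zero entropy on $Y$}\label{s:zero}

In this section $\mu$ is a Borel probability measure on $Y$ invariant
under both $a$ and $S$. It need not be ergodic. All partitions are
restricted to $Y$.

We use the chain rule for conditional information and entropy, and the
continuity of $H_\mu(\cQ\mid\cdot)$ along increasing sequences of
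$\sigma$-algebras, where $\cQ$ is a finite partition (see \cite{Pa,W}).
For a $\sigma$-algebra $\cF=a^{-1}\cF$ they give the usual formula
\begin{equation}\label{e:h}
 \h_\mu(a,\cQ\mid\cF):=\lim_{T\to\infty}\tfrac1TH_\mu(\cQ_1^T\mid\cF)
 =H_\mu(a^{-1}\cQ\mid\cQ_{-\infty}^0\vee\cF).
\end{equation}
We omit $\cF$ when it is trivial. We also use the fact that the
conditional measures for a countably generated $\sigma$-algebra are
carried by its atoms \cite[Ch.~5]{EW}. The following statement takes the
place of measure rigidity.

\begin{theorem}\label{t:zero}
For every such $\mu$ we have $\h_\mu(a,\cP)=0$.
\end{theorem}

\subsection{The past of a chain}
The labels see only the first lattice of $y$. The others are described by
$c(y)=B(y)^{-1}y\in\Omega_0$. Let $\cC_k$ be the finite partition of $Y$
according to the first $k$ terms of $c(y)$, and put
\[
 \cA_k=\cP_{-\infty}^0\vee\cC_k,\qquad\cA=\bigvee_k\cA_k.
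\]
If $y,y'$ lie in the same atom of $\cA$, then $c(y)=c(y')$, so $y'=gy$
with $g=B(y')B(y)^{-1}$. Lemma~\ref{l:shadow}(b) applies for all $t\le0$.
By \eqref{e:conj} it gives $g_{12}=0$, and therefore
\begin{equation}\label{e:atom}
 y'=a^\tau U_sy\qquad\text{with }\tau,s=O(\rho).
\end{equation}

Next, $c(ay)=\gamma(y)c(y)$. So Lemma~\ref{l:shadow}(a) shows that
$\cP_0^1\vee\cC_k=\cP_0^1\vee a^{-1}\cC_k$, and hence
\begin{equation}\label{e:increasing}
 a^{-t}\cA=\cA\vee\cP_1^t\qquad(t\ge1).
\end{equation}
The same identity implies that conditioning on $c$ loses no entropy.

\begin{lemma}\label{l:past}
If $\cF=a^{-1}\cF$, then for every $T\ge1$
\[
 \h_\mu(a,\cP\mid\cF)\le H_\mu(a^{-1}\cP\mid\cA\vee\cF)
 =\tfrac1TH_\mu(\cP_1^T\mid\cA\vee\cF).
\]
\end{lemma}

\begin{proof}
For $\cQ=\cP\vee\cC_k$ the identity gives $\cQ_{-\infty}^0=\cA_k$ and
$\cA_k\vee a^{-1}\cQ=\cA_k\vee a^{-1}\cP$. So by \eqref{e:h}
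\[
 \h_\mu(a,\cP\mid\cF)\le\h_\mu(a,\cQ\mid\cF)
 =H_\mu(a^{-1}\cP\mid\cA_k\vee\cF).
\]
Now let $k\to\infty$. The equality in the lemma follows from
\eqref{e:increasing} and the chain rule.
\end{proof}

\subsection{The limit set carries all the entropy}
The next lemma is the essential use of boundedness.

\begin{lemma}\label{l:unip}
There is $\tau_0=\tau_0(p,\delta)>0$ with the following property. If
$b=a^\tau U_s$ with $|\tau|\le\tau_0$, and some lattice $\Lambda$
satisfies $b^k\Lambda\in\pi(Y)$ for all $k\in\ZZ$, then $s=0$.
\end{lemma}

\begin{proof}
The compact set $K^*=\bigcup_{0\le t\le1}a^t\pi(Y)$ is invariant under
$a^t$ for all real $t$, and \eqref{e:axes} holds for it too. If the lemma
fails, there are $b_j=a^{\tau_j}U_{s_j}$ with $\tau_j\to0$ and $s_j\ne0$,
and lattices $\Delta_j$ whose $b_j$-orbits lie in $K^*$. Replacing
$(b_j,\Delta_j)$ by $(a^tb_ja^{-t},a^t\Delta_j)$ multiplies $s_j$ by $p^t$
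and does not change $\tau_j$. So we may assume that $s_j\to0$ and
$\tau_j/s_j\to0$, and, along a subsequence, that $\Delta_j\to\Delta$.

Given $r\in\RR$, put $k_j=\lfloor r/s_j\rfloor$. Then $k_js_j\to r$ and
$k_j\tau_j\to0$. By \eqref{e:conj}, $(a^\tau U_s)^k=a^{k\tau}U_{\lambda ks}$
for some $\lambda$ between $p^{-|k\tau|}$ and $p^{|k\tau|}$. Hence
$b_j^{k_j}\to U_r$, and so $U_r\Delta\in K^*$ for every $r$. But for a
suitable $r$ the lattice $U_r\Delta$ has a nonzero horizontal vector, a
contradiction.
\end{proof}

For $y\in Y$ let $Z(y)\subset\pi(Y)$ be the nonempty set of subsequential
limits of $\pi(S^ny)$ as $n\to\infty$. Fix a countable base for the
topology of $X$ that is permuted by $a$. Let $\cZ$ be the $\sigma$-algebra
generated by the sets
\[
 \{y\in Y:\pi(S^ny)\in V\text{ for infinitely many }n\},
\]
with $V$ in that base. Then $a^{-1}\cZ=\cZ$, every $F\in\cZ$ satisfies
$S^{-1}F=F$, and $Z$ is constant on the atoms of $\cZ$.

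\begin{lemma}\label{l:relative}
$\h_\mu(a,\cP\mid\cZ)=0$.
\end{lemma}

\begin{proof}
Let $y,y'$ lie in the same atom of $\cA\vee\cZ$, and write $y'=by$ with
$b=a^\tau U_s$ as in \eqref{e:atom}. Since $b$ commutes with $S$,
\[
 bZ(y)=Z(y')=Z(y).
\]
As $\rho$ is small, Lemma~\ref{l:unip} applies to any $\Lambda\in Z(y)$
and gives $s=0$. By Lemma~\ref{l:count}, each atom of $\cA\vee\cZ$
therefore meets $O(T^2)$ elements of $\cP_1^T$. Thus
$H_\mu(\cP_1^T\mid\cA\vee\cZ)\le2\log T+O(1)$. Apply Lemma~\ref{l:past}
and let $T\to\infty$.
\end{proof}

\subsection{Fast returns}
Let $R_N(y)$ be the least $n\ge1$ such that $y$ and $S^ny$ lie in the same
element of $\cP_{-N}^0$.

\begin{lemma}\label{l:return}
For $\mu$-almost every $y$ we have
$\liminf_{N\to\infty}\frac1N\log R_N(y)=0$.
\end{lemma}

\begin{proof}
Kac's lemma \cite{Kac} says that the integral over a set $D$ of the first
return time to $D$ equals $\mu(\bigcup_{n\ge0}S^{-n}D)$. In this form it
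requires neither ergodicity nor invertibility.

Let $\cF\subset\cZ$ be a finite partition, and let $D=P\cap F$ have
positive measure, where $P\in\cP_{-N}^0$ and $F\in\cF$. As $F$ is
$S$-invariant, $R_N$ agrees on $D$ with the first return time to $D$, and
$\int_DR_N\,d\mu\le\mu(F)$. By Jensen's inequality,
\[
 \int_D\log R_N\,d\mu\le\mu(D)\log\frac{\mu(F)}{\mu(D)}.
\]
The sum of the right-hand side over all $D$ is
$H_\mu(\cP_{-N}^0\mid\cF)$. Letting $\cF$ increase to $\cZ$ and using
Lemma~\ref{l:relative}, we get
\[
 \int\log R_N\,d\mu\le H_\mu(\cP_{-N}^0\mid\cZ)=o(N).
\]
Fatou's lemma finishes the proof.
\end{proof}

\subsection{Fast returns leave no entropy}
Call $z\in\CC$ a \emph{slope} of $g\in G$ if $\binom1z$ is an eigenvector
of $g$, that is, if
\begin{equation}\label{e:quadratic}
 g_{12}z^2+(g_{11}-g_{22})z-g_{21}=0.
\end{equation}
A matrix $g\ne\pm\Id$ has at most two slopes. Fix $\epsilon>0$. For an
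integer $T\ge1$ let $D_T$ be the closed set of those $y\in Y$ for which
there are $n$ and $g\in G$ such that
\[
 1\le n\le e^{\epsilon T},\qquad\pi(S^ny)=g\pi(y),\qquad\|g\|\le2,
\]
and $g$ has a slope $z$ with $|z|\le p^{1-T}$. We show that these sets are
thin, and that almost every orbit nevertheless visits them.

\begin{lemma}\label{l:thin}
The intersection of $D_T$ with any atom of $\cA$ meets
$O(T^2e^{\epsilon T})$ elements of $\cP_1^T$.
\end{lemma}

\begin{proof}
Fix $y_0$ in the atom. By \eqref{e:atom}, a point of the intersection has
the form $y=by_0$ with $b=a^\tau U_s$ and $|\tau|,|s|\le1$. Let $n,g,z$ be
as in the definition of $D_T$, and put $g_0=b^{-1}gb$. Then
\[
 \pi(S^ny_0)=g_0\pi(y_0),
\]
and $z_0=p^{-\tau}z-s$ is a slope of $g_0$. The matrix $g_0B(y_0)$ is a
basis of norm $O(1)$ of the lattice $\pi(S^ny_0)\in K$. So for each $n$
there are $O(1)$ possibilities for $g_0$, and none of them is $\pm\Id$, by
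\eqref{e:distinct}. This leaves $O(e^{\epsilon T})$ possibilities for
$z_0$. Since $|s+z_0|\le p^{2-T}$, the parameter $s$ lies in one of
$O(e^{\epsilon T})$ intervals of length $2p^{2-T}$. Apply
Lemma~\ref{l:count} to each of them.
\end{proof}

\begin{lemma}\label{l:visit}
For $\mu$-almost every $y$ there are infinitely many $T$ with
$a^{-2T}y\in D_T$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:return} there are arbitrarily large $N\ge6$ with
$n:=R_N(y)\le e^{\epsilon N/3}$. It suffices to find a suitable $T\ge N/3$
for each of them. Lemma~\ref{l:shadow}(b) and \eqref{e:conj} give $g\in G$
with
\[
 \pi(S^ny)=g\pi(y),\qquad\|g-\Id\|<1,\qquad|g_{12}|\le p^{-N}.
\]
The matrix
\[
 g'=a^{-2T}ga^{2T}
 =\begin{pmatrix}g_{11}&p^{2T}g_{12}\\p^{-2T}g_{21}&g_{22}\end{pmatrix}
\]
carries $\pi(a^{-2T}y)$ to $\pi(S^na^{-2T}y)$. We need it to have norm at
most $2$ and a slope of modulus at most $p^{1-T}$.

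If $g_{12}\ne0$, define $T$ by $p^{-2}<p^{2T}|g_{12}|\le1$. Then
$T>N/2-1\ge N/3$ and $\|g'\|\le2$. The two roots of \eqref{e:quadratic}
for $g'$ have a product of modulus at most $p^{2-2T}$, so one of them is
as required.

If $g_{12}=0$, then $g_{11}\ne g_{22}$. Indeed, otherwise $g=U_s$, with
$s\ne0$ by \eqref{e:distinct}. The matrix $\sqrt{r_n}\,g$ maps $\pi(y)$
into itself, so its trace $2\sqrt{r_n}$ is an integer. Then
$2\sqrt{r_n}(g-\Id)$ maps $\pi(y)$ onto a nonzero group of vertical
vectors of $\pi(y)$, contrary to \eqref{e:axes}. Hence $g'$ has the slope
$p^{-2T}g_{21}/(g_{11}-g_{22})$, and every large $T$ will do.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:zero}]
Let $I_T(y)=-\log\mu_y^{\cA}\big(\cP_1^T(y)\big)$, where $\mu_y^\cA$ is
the conditional measure and $\cP_1^T(y)$ is the element of $\cP_1^T$
containing $y$. By \eqref{e:increasing} and the chain rule,
$I_T=\sum_{t=0}^{T-1}I_1\circ a^t$ almost everywhere. Let $\bar I$ be the
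almost sure limit of the Birkhoff averages of $I_1$ under $a^{-1}$. Then
\begin{equation}\label{e:birkhoff}
 \frac1TI_T(a^{-2T}y)=\frac1T\sum_{t=T+1}^{2T}I_1(a^{-t}y)
 \longrightarrow\bar I(y)\qquad\text{for almost every }y.
\end{equation}
By Lemma~\ref{l:thin}, within an atom of $\cA$ the set
$D_T'=D_T\cap\{I_T\ge2\epsilon T\}$ is covered by $O(T^2e^{\epsilon T})$
sets of conditional measure at most $e^{-2\epsilon T}$. So
$\mu(D_T')=O(T^2e^{-\epsilon T})$, which is summable. By invariance of
$\mu$ and the Borel--Cantelli lemma, almost every $y$ has
$a^{-2T}y\notin D_T'$ for all large $T$. Lemma~\ref{l:visit} now shows
that $I_T(a^{-2T}y)<2\epsilon T$ for infinitely many $T$. So
$\bar I\le2\epsilon$ almost everywhere, by \eqref{e:birkhoff}. Finally,
Lemma~\ref{l:past} with trivial $\cF$ gives
\[
 \h_\mu(a,\cP)\le\int I_1\,d\mu=\int\bar I\,d\mu\le2\epsilon,
\]
and $\epsilon$ was arbitrary.
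\end{proof}

\section{The box dimension of $E_\delta$}\label{s:box}

To pass from dimension to entropy we use Misiurewicz's construction of
invariant measures \cite{Mi}, with an additional average over the shift.

\begin{proposition}\label{p:box}
The set $E_\delta$ has box dimension zero.
\end{proposition}

\begin{proof}
Suppose not. Then there is $\kappa>0$ such that, for infinitely many $N$,
the set $E_\delta$ has a $p^{-N}$-separated subset $\Sigma$ with at least
$e^{\kappa N}$ elements. For each $u\in\Sigma$ choose $y_u\in\Omega_0$
satisfying \eqref{e:cone}. Put $M=\lfloor\sqrt N\rfloor$. Let $\nu_n$ be
the distribution of $a^MS^nU_uy_u$ when $u$ is uniformly distributed on
$\Sigma$, and let
\[
 \mu_N=\frac1{MN}\sum_{n=0}^{M-1}\sum_{t=0}^{N-1}a^t_*\nu_n.
\]
By \eqref{e:cone} these measures are carried by the compact set
$\pi^{-1}(K)$. Pass to a subsequence with a weak$^*$ limit $\mu$. Applying
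$a$ or $S$ changes $\mu_N$ by at most $2/M$ in total variation. So $\mu$
is invariant under both maps, and consequently $\mu(Y)=1$.

The measure $\mu$ does not depend on $\rho$, which we now choose. The
label is constant near $y$ unless a nonzero vector of $\pi(y)$ has a
coordinate in $\rho\ZZ$. For a given $y\in Y$ this happens for only
countably many $\rho$, by \eqref{e:axes}. By Fubini's theorem we can
therefore take $\rho$ as small as needed and such that the elements of
$\cP$ have $\mu$-null boundaries.

Fix $n<M$. A lattice has $O(1)$ sublattices of index at most $p$, so
$\pi(S^ny_u)$ takes $e^{O(M)}$ values. Hence $\Sigma$ splits into
$e^{O(M)}$ classes of diameter at most $\rho p^{-M}$, on each of which
this lattice is constant. Suppose that $u,u'$ are in one class, and that
the points $x=a^MS^nU_uy_u$ and $x'=a^MS^nU_{u'}y_{u'}$ are in one element
of $\cP_0^{N-1}$. Then $\pi(x')=U_s\pi(x)$, where $s=p^M(u'-u)$ and
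$|s|\le\rho$. The integer matrix $B(x')^{-1}U_sB(x)$ is $\Id+O(\rho)$, so
$B(x')B(x)^{-1}=U_s$. Lemma~\ref{l:shadow}(b) gives $p^{N-1}|s|<1$. Thus
$|u-u'|<p^{-N}$, and so $u=u'$.

It follows that each element of $\cP_0^{N-1}$ has $\nu_n$-measure at most
$e^{O(M)-\kappa N}$. Fix $T\ge1$. For each $j\in\{0,\dots,T-1\}$,
subadditivity of entropy then gives
\[
 \kappa N-O(M)\le H_{\nu_n}(\cP_0^{N-1})\le T\log|\cP|+
 \sum_{\substack{0\le t<N\\t\equiv j\ (\mathrm{mod}\ T)}}
 H_{a^t_*\nu_n}(\cP_0^{T-1}).
\]
Sum over $j$ and $n$, and divide by $MN$. Since entropy is concave in the
measure, we obtain $H_{\mu_N}(\cP_0^{T-1})\ge\kappa T-o(1)$ as
$N\to\infty$. The elements of $\cP_0^{T-1}$ have $\mu$-null boundaries, so
$H_\mu(\cP_0^{T-1})\ge\kappa T$. This holds for every $T$. Hence
$\h_\mu(a,\cP)\ge\kappa$, contradicting Theorem~\ref{t:zero}.
\end{proof}

\section{Conclusion}\label{s:concl}

\subsection{Proof of Theorems \ref{t:MT} and \ref{t:main}}
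By Proposition~\ref{p:box}, the set
\[
 E=\QQ\cup\bigcup_{k\ge2}E_{1/k}
\]
is a countable union of sets of box dimension zero, and so is each of its
subsets. Such a set has Hausdorff dimension zero. It remains to show that,
for $p$ prime, every $u\notin E$ satisfies \eqref{e:EK} and \eqref{e:MT}.

Given $v\in\QQ_p$, let $m=\max(1,|v|_p)$, a power of $p$. Both $mv$ and
$m$ lie in $\ZZ_p$, and at least one of them is a unit. Hence
\[
 \Lambda_n=\{(q,-q_0)\in\ZZ^2:m(qv-q_0)\in p^n\ZZ_p\}
\]
is the kernel of a homomorphism from $\ZZ^2$ onto $\ZZ/p^n\ZZ$. These
lattices form a chain in $\Omega_0$ with $r_n=p^n$, and
$|qv-q_0|_p\le m/r_n$ on $\Lambda_n$. So Proposition~\ref{p:dani} yields
\eqref{e:EK}.

For the chain $\Lambda_n=p^n\ZZ\times\ZZ$ we have $|q|_p\le1/r_n$ on
$\Lambda_n$, and the same proposition yields \eqref{e:MT}. \qed

\medskip
Note that $E$ does not depend on $v$, so one exceptional set serves for
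all $v\in\QQ_p$ at once.

\subsection{$\cD$-adic pseudo-norms}
Let $\cD=(r_n)_{n\ge0}$ be a strictly increasing sequence of integers with
$r_0=1$ and $r_n\mid r_{n+1}$, and put $|q|_\cD=\inf\{1/r_n:r_n\mid q\}$.
The analogue of Theorem~\ref{t:MT} for geometric progressions $\cD$ is
discussed in \cite[\S5.3]{EK}. The case of general bounded ratios is left
open there; see also \cite[\S1.3]{BV}. It follows at once from what we
have proved.

\begin{theorem}
If the ratios $r_{n+1}/r_n$ are bounded, then the real numbers $u$ with
$\liminf_{q\to\infty}q\cdot|q|_\cD\cdot\langle qu\rangle>0$ form a
countable union of sets of box dimension zero.
\end{theorem}

\begin{proof}
Let the integer $p$ bound the ratios, and define $E$ as above. The
lattices $\Lambda_n=r_n\ZZ\times\ZZ$ form a chain in $\Omega_0$, and
$|q|_\cD\le1/r_n$ on $\Lambda_n$. By Proposition~\ref{p:dani}, every $u$
in question belongs to $E$.
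\end{proof}

\end{document}
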